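\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pf}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\LL}{\mathfrak L}
\newcommand{\ii}{\mathrm i}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\re}{Re}
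\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Pfaffian functions, quadratures and the Pfaffian closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freitag, Jimenez and Nagloo characterized the complex Pfaffian solutions of differential equations internal to the constants. We remove the internality hypothesis, and treat real Pfaffian functions as well. We then show that a holomorphic function has Pfaffian real part on some domain exactly when it is Liouvillian, and that it is definable in the Pfaffian closure of the real field on some domain exactly when it is obtained by quadratures and implicit functions. The first statement solves the local form of a problem of Freitag. The second implies that the modular $j$-function is not definable from Pfaffian functions on any disc, as Binyamini and Novikov suspected.
\end{abstract}

\maketitle
\tableofcontents

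\section{Introduction}

A solution of an algebraic differential equation can be related to Khovanskii's theory \cite{Kho} in three ways. It can be a Pfaffian function, it can have Pfaffian real and imaginary parts, or its graph can be definable from Pfaffian functions. We give a necessary and sufficient condition for each property, with no assumption on the equation. As in \cite{FJN}, the domain is allowed to shrink: a function has a property \emph{somewhere} if its restriction to some nonempty open set has it.

\subsection{Pfaffian}

Let $k$ be $\R$ or $\C$. Analytic functions $f_1,\dots,f_s$ on a domain in $k^n$ form a \emph{Pfaffian chain} if the partial derivatives of each $f_j$ lie in $k[x,f_1,\dots,f_j]$. The members of such chains are the \emph{$k$-Pfaffian} functions. Call a linear algebraic group over $k$ \emph{$k$-eulerian} if its Lie algebra, modulo the radical, is a sum of copies of $\mathfrak{sl}_2(k)$. For $k=\C$ these are the eulerian groups of Singer \cite{Sin85}, those having a subnormal series with quotients finite, $\mathbb G_a$, $\mathbb G_m$ or $\mathrm{PSL}_2$.

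The main theorem of Freitag, Jimenez and Nagloo \cite[Theorem A]{FJN} concerns ordinary equations whose generic type is internal to the constants. Such an equation has a generic $\C$-Pfaffian solution if and only if its binding group is eulerian. Without internality, they characterize the larger class of rationally Pfaffian types and leave the Pfaffian case open, already in order one. For $k=\R$ they obtain necessary conditions. Our first theorem covers all equations and both fields.

\begin{mainthm}\label{A}
An analytic function $f$ of one variable $x\in k$ is somewhere $k$-Pfaffian if and only if, on some subdomain, there is a tower of differential fields of meromorphic functions, from $k(x)$ to a finite extension of $k(x)\gen f$, in which each step $K\subset M$ has one of the following forms:
\begin{enumerate}
\item[(a)] $M=K(u)$ with $u'\in K[u]$;
\item[(b)] $M$ lies in a Picard--Vessiot extension of $K$ with $k$-eulerian group.
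\end{enumerate}
\end{mainthm}

The point is that the tower is algebraic over $k(x)\gen f$. The auxiliary functions of an unknown Pfaffian chain have been eliminated. The version for types, Corollary \ref{types}, can be tested on any unrefinable analysis. In order one, the Pfaffian equations are exactly the pullbacks of the polynomial equations $u'=P(u)$ (Theorem \ref{orderone}). This answers the question closing \cite[\S3.4]{FJN}, and removes the irrationality hypothesis from \cite[Theorem B]{FJN}.

\subsection{Real and imaginary parts}

Khovanskii's bounds concern real functions, so one wants to know when a holomorphic function has $\R$-Pfaffian real and imaginary parts. Macintyre \cite{Mac} showed that integrals of algebraic functions do. Freitag \cite{Fre} showed that nonalgebraic solutions of strongly minimal equations of order at least two do not, and asked for a characterization \cite[\S3.4]{Fre}. The problem is raised again in \cite[\S1.1]{FJN}. Its local form has the following answer.

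\begin{mainthm}\label{B}
Let $f$ be holomorphic on a domain in $\C^n$. Then $\re f$ and $\im f$ are somewhere $\R$-Pfaffian if and only if $f$ is Liouvillian.
\end{mainthm}

By the Cauchy--Riemann equations, it is equivalent to ask this of $\re f$ alone.

\subsection{Definability and solvability}

Let $\Pf$ be Speissegger's Pfaffian closure of the real field \cite{Spe}. The structures $\R_{\mathrm{Pfaff}}$ and $\R_{\mathrm{rPfaff}}$, generated by the total and by the restricted Pfaffian functions, are reducts of $\Pf$. Binyamini and Novikov \cite{BN} remarked that they saw no reason for the $j$-function to be Pfaffian, or even definable from Pfaffian functions. Freitag \cite{Fre} proved that it is not Pfaffian, using strong minimality. Strong minimality cannot decide definability: Poizat's equation $yy''=y'$, $y'\neq0$, is strongly minimal, yet it is solved by inverting $\int dy/(\log y+c)$.

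Say that a holomorphic germ is \emph{obtained by quadratures} if it belongs to the smallest class of germs, in any number of variables, that contains the polynomials and is closed under composition, partial derivatives, the implicit function theorem, and primitives of closed $1$-forms. Say that $f$ has \emph{finite order} if $k(x)\gen f$ has finite transcendence degree. To such an $f$ we attach a Lie algebra $\g(f)$, possibly of infinite dimension (Definition \ref{defg}). In the internal case it is the Lie algebra of the binding group.

\begin{mainthm}\label{C}
For $f$ holomorphic on a domain in $\C^n$, the following are equivalent:
\begin{enumerate}
\item $f$ is somewhere definable in $\Pf$;
\item $f$ has finite order and $\g(f)$ is solvable;
\item the germs of $f$ at a dense set of points are obtained by quadratures.
\end{enumerate}
\end{mainthm}

\begin{maincor}
None of the following functions is definable in $\Pf$ on any complex disc:
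\begin{itemize}
\item the modular function $j$;
\item the Airy function $\mathrm{Ai}$;
\item the elliptic period ${}_2F_1(\frac12,\frac12;1;z)$.
\end{itemize}
\end{maincor}

Thus restricted Noetherian functions need not be definable in $\Pf$. Since $\mathrm{Ai}$ is Pfaffian on a real interval, $\Pf$ is also not closed under local complexification. Theorem \ref{realcrit} gives the corresponding criterion for real analytic functions.

\subsection{Relationships between the classes}

The first row below gives the criteria for a function whose type over $\C(z)^{\alg}$ is internal to the constants, with binding group $G$. Its middle entry is the theorem of \cite{FJN}, and the other two are Corollary \ref{internal}. The remaining rows separate the classes.

\begin{center}
\begin{tabular}{c|ccc}
 & Pfaffian real part & $\C$-Pfaffian & definable in $\Pf$\\ \hline
$G$ & solvable linear & eulerian & solvable\\ \hline
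Lambert $W$ & no & yes & yes\\
$\wp$ & no & no & yes\\
$\mathrm{Ai}$ & no & yes & no\\
$j$ & no & no & no
\end{tabular}
\end{center}

The middle column comes from \cite{FJN,Fre}. The functions $W$ and $\wp$ are inverses of Liouvillian functions, and $W$ is not Liouvillian \cite{BCDJ}.

\subsection{Organization and techniques of the paper}

Section \ref{prelim} collects the background. Theorems \ref{A} and \ref{B} are proved in Section \ref{pfaff}. The first uses the theorem of \cite{FJN}, together with a count of poles on the smallest quotient of an order one equation. Such quotients go back to Hrushovski and Itai \cite{HI}, and the count extends the computations of \cite[\S3.4]{FJN}.

Theorem \ref{C} is proved in Section \ref{defin}, starting from the description of definable sets by Lion and Speissegger \cite{LS10}. The algebra $\g(f)$ is an elementary variant of the infinitesimal Galois groups of Umemura \cite{Ume} and Malgrange \cite{Mal}, though we use no result of those theories. The link between solvability and quadratures goes back to Lie; see \cite{Sin92,Cas} for Liouvillian first integrals. Our use of horizontal forms follows Ax \cite{Ax}, and the comparison of a function with its conjugate is familiar from nondefinability proofs such as \cite{Bia}.

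\section{Preliminaries}\label{prelim}

\subsection{Fields of functions}

Let $x=(x_1,\dots,x_n)$ be coordinates on $k^n$, with derivations $\partial_i$. A \emph{field of functions} is a subfield of $\bigcup_m\mathrm{Mer}(U_m)$, for some decreasing sequence of domains $U_m\subset k^n$, that contains $k(x)$ and is stable under the $\partial_i$. Its constant field is $k$. It has \emph{finite type} if it is finitely generated as a field over $k$. This holds for $k(x)\gen f$ when $f$ has finite order. We write $\tilde F=F(\ii)$ in the real case and $\tilde F=F$ in the complex case.

A tower of differential fields $K=L_0\subset\dots\subset L_s$ is \emph{Pfaffian} if $L_j=L_{j-1}(b_j)$ and the derivatives of $b_j$ lie in $L_{j-1}[b_j]$. Elements and subfields of $L_s$ are then \emph{Pfaffian over $K$}. A finite extension is a Pfaffian tower of length one. A function is somewhere $k$-Pfaffian exactly when it lies in a Pfaffian tower of fields of functions over $k(x)$, because denominators can be inserted in a chain using $\partial_i(1/g)=-(1/g)^2\partial_ig$.

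The tower is \emph{Liouvillian} if, for each $j$, either $b_j$ is algebraic over $L_{j-1}$, or all $\partial_ib_j$ lie in $L_{j-1}$, or all $\partial_ib_j/b_j$ do. A holomorphic function is Liouvillian if it lies in such a tower of fields of functions over $\C(z)$.

Suppose $n=1$ and $K$ has finite type. If $k=\C$, let $K^c$ be its algebraic closure. If $k=\R$, choose a point of the domain, order $K$ by the sign just to the right of that point, and let $K^c$ be the real closure. In both cases, finite extensions of $K$ inside $K^c$ are fields of functions on a subdomain.

A \emph{Picard--Vessiot extension} of $K$ is a field of functions $N=K(Y)$, with $Y$ a fundamental matrix of a linear system over $K$. Its group is $\Gal(\tilde N/\tilde K)$. For $k=\R$, conjugation defines a real structure on this group, and the intermediate differential fields of $N/K$ correspond to the subgroups defined over $\R$.

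\subsection{Model theory}

We work in a sufficiently saturated $\mathcal U\models\mathrm{DCF}_0$, with the terminology of \cite{GST}. Here $K$ is an algebraically closed differential field. The \emph{order} of a tuple $a$ is $\trdeg(K\gen a/K)$, and $a$ is \emph{internal} if $\tp(a/K)$ is internal to the constants.

\begin{fact}[{\cite[\S3.2]{FJN}}]\label{fjn}
An internal tuple is Pfaffian over $K$ if and only if its binding group is eulerian. In particular, that group is then linear.
\end{fact}

\begin{fact}[{\cite[Chapter VI]{Kol}; see also \cite{JM,KRS}}]\label{kolchin}
\leavevmode
\begin{enumerate}
\item If $e$ is internal and $K\gen e$ has no new constants, then $e$ lies in a strongly normal extension of $K$ generated by the Galois conjugates of $e$. Its group is the binding group, and is connected. If the group is linear, the extension is Picard--Vessiot.
\item If $N/K$ is strongly normal with group $G$, then $\Lie G$ is the algebra of $K$-derivations of $N$ commuting with the given derivation. These span all $K$-derivations of $N$ over $N$.
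\item An intermediate differential field of transcendence degree one in a Picard--Vessiot extension of $K$ is generated by a solution of a Riccati equation $u'=c_2u^2+c_1u+c_0$ over $K$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[\S7.4]{GST}, \cite[Proposition 2.3]{MP}}]\label{dichotomy}
Let $a$ have finite positive order. If $\tp(a/K)$ is nonorthogonal to the constants, then $K\gen a\setminus K$ contains an internal element. Otherwise $K\gen a^{\alg}$ contains a tuple of $U$-rank one over $K$.
\end{fact}

Hrushovski proved that order one strongly minimal sets orthogonal to the constants are trivial and $\aleph_0$-categorical; see \cite{FM}. We use the following standard form of this result.

\begin{fact}\label{trivial}
Let $a_1,a_2$ have order one over $K$, with types orthogonal to the constants.
\begin{enumerate}
\item Only finitely many realizations of $\tp(a_1/K)$ lie in $K\gen{a_1}^{\alg}$.
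\item If $a_1,a_2$ are nonalgebraic and interalgebraic over some differential field $L\supset K$, then they are interalgebraic over $K$.
\end{enumerate}
\end{fact}

\subsection{Differential equations on algebraic curves}

Let $K$ still be algebraically closed, and let $M/K$ be a function field of one variable with a derivation extending that of $K$. A \emph{pole} of $M$ is a place of $M/K$ whose valuation ring is not stable under the derivation. The field $K(u)$ has no pole other than $u=\infty$ if and only if $u'\in K[u]$. Indeed, the finite valuation rings are localizations of $K[u]$, and their intersection is $K[u]$.

\begin{lem}\label{poles}
Let $L\supset K$ be an algebraically closed differential field and let $b'\in L[b]$. If $M$ is a differential subfield of $L(b)$ not contained in $L$, then $M$ has genus zero and at most one pole.
\end{lem}

\begin{proof}
The fields $M$ and $L$ are linearly disjoint over $K$, so the genus is zero by L\"uroth's theorem. Each place $v$ of $M/K$ extends to a place $w$ of $L(b)/L$, and $\mathcal O_v=\mathcal O_w\cap M$. If $v$ is a pole, so is $w$, and therefore $w$ is the place $b=\infty$.
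\end{proof}

The next lemma is a form of the classical description of functions with an algebraic addition theorem.

\begin{lem}\label{addition}
Let $\lambda_1,\lambda_2$ be nonzero rational $1$-forms on irreducible curves $C_1,C_2$ over $K$. Suppose $(\lambda_1+\lambda_2)\wedge dw=0$ for some nonconstant $w\in K(C_1\times C_2)$. Then there are a connected one-dimensional algebraic group $G$, an invariant form $\eta$ on $G$, and rational maps $g_l:C_l\to G$ with $\lambda_l=g_l^*\eta$.
\end{lem}

\begin{proof}
Every rational form on a curve is the pullback of an invariant form on a generalized Jacobian \cite[Chapter V]{Ser}. Taking a product, we get a connected commutative group $J$, an invariant form $\eta$, and rational maps $g_l:C_l\to J$ with $\lambda_l=g_l^*\eta$. Passing to a quotient, we may assume that $\eta$ vanishes on no nontrivial connected algebraic subgroup. It then vanishes on no irreducible curve $Z\subset J$. Otherwise it would vanish on the group generated by $Z-Z$, which is the image of some $Z^{2m}$ under the alternating sum.

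The map $g_1+g_2$ pulls $\eta$ back to $\lambda_1+\lambda_2$, so it contracts the components of the general level curves of $w$. The closure $Z$ of its image is thus a curve. Let $Z_l$ be the closure of $g_l(C_l)$, also a curve. We have $Z_1+z=Z$ for every $z\in Z_2$. Hence the identity component $G$ of the stabilizer of $Z_1$ has dimension one, and $Z_1,Z_2$ are cosets of $G$. Translate the $g_l$ into $G$.
\end{proof}

\subsection{Horizontal forms}\label{horizontal}

Let $F\supset k(x)$ be a differential field with constants $k$. For a differential subfield $K$, the Lie derivatives
\[\nabla_i(a\,db)=\partial_ia\,db+a\,d(\partial_ib)\]
act on the K\"ahler differentials $\Omega_{F/K}$. An element killed by all $\nabla_i$ is \emph{horizontal}. We use two standard properties of differential modules. Horizontal elements that are independent over $k$ are independent over $F$. If a module is spanned by horizontal elements, so is every subspace stable under the $\nabla_i$.

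Let $W_F\subset\Omega_{F/k}$ be the annihilator of the $\partial_i$. It is isomorphic to $\Omega_{F/k(x)}$, and is spanned by the forms
\[\theta a=da-\sum_i\partial_ia\,dx_i,\qquad a\in F.\]
For $\omega\in W_F$, Cartan's formula reads $\nabla_i\omega=\iota_{\partial_i}d\omega$. Let $H_F$ be the $k$-space of horizontal elements of $W_F$. We call $F$ \emph{full} if $H_F$ spans $W_F$.

Every field of functions $F$ of finite type lies in a full one. Take a transcendence basis $a$ of $F/k(x)$, viewed as a column, and write $\nabla_i\theta a=B_i\,\theta a$. The \emph{linearized system} $\partial_iY=B_iY$ is integrable, so it has an analytic fundamental matrix $Y$ on a small ball. Put $F^{(1)}=F(Y)$. The entries of $Y^{-1}\theta a$ are horizontal. Iterating, we obtain the full field
\[\hat F=\bigcup_mF^{(m)},\qquad F^{(m+1)}=(F^{(m)})^{(1)}.\]
For $k=\C$, uniqueness of Picard--Vessiot extensions shows that $\hat F$ is unique up to differential isomorphism over $F$. For $k=\R$ it may depend on the balls chosen. Every full $A\supset F$ contains a copy of $\hat F$, for a suitable choice. Indeed, the stable subspace $AW_F$ has a horizontal basis $\omega$, and writing $\theta a=Y\omega$ gives a fundamental matrix over $A$.

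\begin{lem}\label{hol}
Let $A$ be a full real field of functions on $\C^n=\R^{2n}$, and let $A^{\hol}\subset\tilde A$ be the common kernel of the $\partial/\partial\bar z_i$. Then $A^{\hol}$ is a full complex field of functions in $z$. It is linearly disjoint over $\C$ from its complex conjugate.
\end{lem}

\begin{proof}
The stable subspace $\tilde AW_{A^{\hol}}$ of $W_{\tilde A}$ is spanned by horizontal elements. The Lie derivatives along the $\partial/\partial\bar z_i$ kill $W_{A^{\hol}}$. So the coordinates of a horizontal element in a basis of $W_{A^{\hol}}$ lie in $A^{\hol}$, which proves fullness. For the second claim, an identity $\sum a_l(z)\overline{b_l(z)}=0$ on a ball implies $\sum a_l(z)\overline{b_l(w)}=0$ for independent $z$ and $w$.
\end{proof}

\section{Pfaffian types and functions}\label{pfaff}

\subsection{Order one equations}

In this subsection $K$ is an algebraically closed ordinary differential field, and $M=K\gen a$ with $a$ of order one.

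\begin{lem}\label{core}
Suppose $\tp(a/K)$ is orthogonal to the constants. Among the differential fields $M'$ with $K\subsetneq M'\subset M^{\alg}$ there is a smallest one, $M_0$. If $M$ is Pfaffian over $K$, then $M_0$ has genus zero and at most one pole.
\end{lem}

\begin{proof}
Let $e$ code the finite set of realizations of $\tp(a/K)$ in $M^{\alg}$, and put $M_0=K\gen e$. Since $a$ is algebraic over $M_0$, we have $M_0\ne K$. Every automorphism of $\mathcal U$ over $K$ that preserves $M^{\alg}$ fixes $e$. This applies to the automorphisms fixing a field $M'$ as above, since $(M')^{\alg}=M^{\alg}$. Hence $M_0\subset M'$.

Take a Pfaffian tower containing $M$, and the first step $L\subset L(b)$ at which $a$ becomes algebraic. Replace $L$ by its algebraic closure. If an automorphism $\tau$ fixes $L(b)$, then $a$ and $\tau a$ are nonalgebraic and interalgebraic over $L$. By Fact \ref{trivial}(2), $\tau$ preserves $M^{\alg}$, so it fixes $e$. Thus $M_0\subset L(b)$, and Lemma \ref{poles} applies.
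\end{proof}

\begin{thm}\label{orderone}
The field $M$ is Pfaffian over $K$ if and only if there is $u\in M\setminus K$ with $u'\in K[u]$.
\end{thm}

\begin{proof}
The condition is sufficient because $M/K(u)$ is finite. Suppose $M$ is Pfaffian. If $\tp(a/K)$ is orthogonal to the constants, take a generator $u$ of $M_0$ that puts the pole, if any, at infinity. Otherwise take an internal $e\in M\setminus K$. If $K\gen e$ has a new constant, let $u$ be that constant. If not, Facts \ref{fjn} and \ref{kolchin} show that $K\gen e$ is generated by a solution of a Riccati equation.
\end{proof}

\begin{cor}
Let $R\in\C(y)$ be nonzero. A nonconstant solution of $y'=R(y)$ is somewhere $\C$-Pfaffian if and only if $dy/R(y)=du/P(u)$ for some nonconstant $u\in\C(y)$ and some polynomial $P$. In particular, whenever $0,1,a,b$ are distinct,
\[y'=\frac{(y-a)(y-b)}{y(y-1)}\]
has no nonconstant $\C$-Pfaffian solution.
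\end{cor}

\begin{proof}
Since $x$ is Pfaffian over $\C$, the first claim is Theorem \ref{orderone} with $K=\C$. In the example, $\omega=dy/R(y)$ has two distinct zeros, and its only multiple pole is a double pole at infinity. Suppose $\omega=u^*\nu$ with $\nu=dt/P(t)$. At a point $q$ with ramification index $e$,
\[\operatorname{ord}_q\omega+1=e\,(\operatorname{ord}_{u(q)}\nu+1).\]
So $u$ is unramified at $\infty$, and $\infty$ is the only point in its fibre. Hence $u$ has degree one. This is impossible, as $\nu$ has at most one zero.
\end{proof}

\subsection{Equations of arbitrary order}

We treat the complex and real cases together. Accordingly, \emph{closed} means either algebraically closed throughout, or real closed throughout.

\begin{prop}\label{step}
Let $K\subsetneq E\subset T$ be closed ordinary differential fields. Suppose that $T$ is algebraic over the top of a Pfaffian tower $K=L_0\subset\dots\subset L_s\subset T$, and that no closed differential field lies strictly between $K$ and $E$. Then $E$ is algebraic over a subfield of one of the following forms:
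\begin{itemize}
\item $K(u)$, with $u'\in K[u]$;
\item $K\gen e$, with $e$ internal over $\tilde K$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\sigma$ generate $\Gal(\tilde T/T)$, a group of order one or two. Choose a tuple $a$ in $E$ with $E$ algebraic over $K\gen a$.

Suppose $\tp(a/\tilde K)$ is nonorthogonal to the constants. The internal elements of $\tilde K\gen a$ form a $\sigma$-stable differential field, larger than $\tilde K$ by Fact \ref{dichotomy}. Its fixed field has the form $K\gen e$, and the closure of $K\gen e$ in $E$ must be $E$.

Suppose now that $\tp(a/\tilde K)$ is orthogonal to the constants. Take a tuple $c$ in $\tilde E$ of $U$-rank one over $\tilde K$. Its order over $\tilde L_j$ decreases by at most one at each step and ends at zero. By minimality it becomes zero as soon as it decreases. So $c$ has order one over $\tilde K$.

If $c$ and $\sigma c$ were independent over $\tilde K$, the pair would have order one over some $\tilde L_j$. As $\tilde L_j$ is $\sigma$-stable, $c$ and $\sigma c$ have the same order over it. They would therefore be nonalgebraic and interalgebraic over $\tilde L_j$, contradicting Fact \ref{trivial}(2). Hence $\tilde K\gen c^{\alg}$ is $\sigma$-stable, and so equals $\tilde E$.

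The field $M_0$ of Lemma \ref{core} is $\sigma$-stable by uniqueness. It has genus zero and at most one pole. Its fixed field is rational over $K$: in the real case it is formally real, so it is not the function field of the conic without points. The pole, being unique, is $K$-rational. A generator $u$ that puts it at infinity satisfies $u'\in K[u]$.
\end{proof}

Together with Fact \ref{fjn} and concatenation of towers, this gives the criterion for types.

\begin{cor}\label{types}
Let $a$ have finite order over an algebraically closed $K$. Let $K=E_0\subset\dots\subset E_m=K\gen a^{\alg}$ be any maximal chain of algebraically closed differential fields. Then $a$ is Pfaffian over $K$ if and only if each $E_j$ is the algebraic closure either of $E_{j-1}(u)$ with $u'\in E_{j-1}[u]$, or of $E_{j-1}\gen e$ with $e$ internal and with eulerian binding group.
\end{cor}

For functions, we must also keep track of real forms.

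\begin{lem}\label{lie}
Let $G$ be a connected linear algebraic group over $k$, and $S$ a $k$-subgroup containing no nontrivial normal algebraic subgroup of $G$. Suppose that a chain of subalgebras, each of codimension at most one in the preceding one, leads from $\Lie G$ to a subalgebra of $\Lie S$. Then $G$ is $k$-eulerian.
\end{lem}

\begin{proof}
By Lie's classification of finite-dimensional Lie algebras of vector fields on the line, $\mathfrak{sl}_2(k)$ is the only finite-dimensional simple Lie algebra over $k$ with a subalgebra of codimension one. Suppose a Levi subalgebra of $\Lie G$ has some other simple factor. All $G(k)$-conjugates of that factor lie in every term of the chain. They span a nonzero ideal inside $\Lie S$. This ideal is $G$-stable, so it lies in the Lie algebra of $\bigcap_ggSg^{-1}=1$, a contradiction.
\end{proof}

\begin{lem}\label{euler}
Let $K$ be a field of functions of one variable, of finite type. A Picard--Vessiot extension $N/K$ with $k$-eulerian group $G$ lies in a Pfaffian tower of fields of functions over $K$, on a subdomain of any prescribed subdomain.
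\end{lem}

\begin{proof}
There is a chain of connected $k$-subgroups from $G^\circ$ to $1$ with steps of codimension one. First replace the simple factors of $G^\circ/\mathrm{Rad}\,G^\circ$ by Borel subgroups, one at a time. The remaining group is solvable, and every torus over $k$ is isogenous to a product of one-dimensional tori, so the chain can be completed.

The fixed field of $G^\circ$ is finite over $K$. Let $L\subset L'$ be two consecutive fixed fields, and work inside $N^c$. By Fact \ref{kolchin}(3), the extension $L^cL'/L^c$ has genus zero and no poles after adjoining $\ii$. As in Proposition \ref{step}, it is generated by some $u$ with $u'\in L^c[u]$. Only finitely many algebraic elements are needed in all, so the resulting tower is realized on a subdomain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Sufficiency follows from Lemma \ref{euler} by concatenating towers.

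For necessity, let $T$ be the closure of the top of a Pfaffian tower containing $f$. Inside $T$, take a maximal chain of closed differential fields
\[k(x)^c=E_0\subset\dots\subset E_m=k(x)\gen f^c.\]
Proposition \ref{step} gives a tuple $e_j$ with $E_j$ algebraic over $E_{j-1}\gen{e_j}$, which either solves a polynomial equation of order one or is internal. In the internal case, Facts \ref{fjn} and \ref{kolchin}(1) place $e_j$ in the Picard--Vessiot extension of $\tilde E_{j-1}$ for some system $Y'=B_jY$. In the real case we add the conjugate system and change basis. So we may assume that $B_j$ has entries in $E_{j-1}$.

Choose successively subfields $K_j\subset E_j$ of finite type, with $E_j/K_j$ algebraic, with $M_j=K_{j-1}\gen{e_j}\subset K_j$, and with $f\in K_m$. Take $K_{j-1}$ large enough that the description of $e_j$ above holds over it, and that the group of $B_j$ over $\tilde K_{j-1}$ is connected. We obtain a tower
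\[k(x)\subset K_0\subset M_1\subset K_1\subset\dots\subset M_m\subset K_m\]
of fields of functions on a subdomain, with $K_m$ finite over $k(x)\gen f$. Every step has the form (a), except possibly the steps $K=K_{j-1}\subset M=M_j$ with $e_j$ internal.

Consider such a step. Shrink the domain so that $B_j$ has a $k$-analytic fundamental matrix $Y$, and put $N=K(Y)$. By uniqueness of the Picard--Vessiot extension for $B_j$ over $\tilde M$, we have $\tilde M(Y)=\tilde K(Y)$. Hence $M\subset N$. Replace $N$ by the fixed field of the largest normal subgroup contained in $S=\Gal(\tilde N/\tilde M)$. This is again a Picard--Vessiot extension; in the real case, use the real and imaginary parts of a complex fundamental matrix. Its group $G$ is connected, and $S$ now contains no nontrivial normal subgroup.

Take a Pfaffian tower of fields of functions $K=L_0\subset\dots\subset L_s$ containing $M$. The groups $\Gal(\tilde NL_l/\tilde L_l)$ form a descending chain of $k$-subgroups of $G$ ending inside $S$. Their dimensions $\trdeg(NL_l/L_l)$ drop by at most one at each step. By Lemma \ref{lie}, $G$ is $k$-eulerian, so the step has the form (b).
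\end{proof}

\subsection{Real and imaginary parts}

\begin{proof}[Proof of Theorem \ref{B}]
The germs at a given point whose real and imaginary parts are Pfaffian form a ring closed under primitives of closed forms. This ring is also closed under $w\mapsto e^w$: adjoin $e^{\re w}$, then $t=\tan((\im w-c)/2)$ for a suitable constant $c$, then $1/(1+t^2)$. Algebraic operations preserve the property at general points. So Liouvillian functions have real and imaginary parts that are somewhere Pfaffian.

Conversely, let $\R(\re z,\im z)=F_0\subset\dots\subset F_s$ be a real Pfaffian tower containing $\re f$ and $\im f$, with $F_j=F_{j-1}(b_j)$. Put $A=\hat F_s$. Let $\mathbb U$ be an algebraic closure of $\tilde A$, and extend complex conjugation to an automorphism $\sigma$ of $\mathbb U$. Let $E_1$ be the algebraic closure of $A^{\hol}$ in $\mathbb U$, and let $\Lambda_1$ be the union of all Liouvillian towers over $\C(z)$ in $E_1$. Put $E_2=\sigma E_1$ and $\Lambda_2=\sigma\Lambda_1$. These four fields are algebraically closed and stable under all $2n$ derivations, and $\sigma$ exchanges the indices. By Lemma \ref{hol}, $E_1$ and $E_2$ are algebraically independent over $\C$, and each $\Omega_{E_l/\Lambda_l}$ is spanned by horizontal elements.

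We show by induction on $j$ that
\begin{equation}\label{indep}
F_j\text{ is algebraically independent from }E_1E_2\text{ over }\Lambda_1\Lambda_2.
\end{equation}
For $j=s$, this makes $f\in E_1\cap\tilde F_s$ algebraic over $\Lambda_1\Lambda_2$, so that $f\in\Lambda_1$. A tower in $E_1$ can be realized on a small ball, and the theorem follows.

The case $j=0$ is trivial. Suppose \eqref{indep} holds for $j-1$ and fails for $j$. Put $K=(\Lambda_1\Lambda_2F_{j-1})^{\alg}$ and $b=b_j$. Then $b\notin K$, and $b$ is algebraic over $KE_1E_2$. Thus $db$ is a nonzero element of the subspace
\[(\mathbb U\otimes\Omega_{E_1/\Lambda_1})\oplus(\mathbb U\otimes\Omega_{E_2/\Lambda_2})\subset\Omega_{\mathbb U/K}.\]
Since $K(b)$ is a differential field, the line $\mathbb U\,db$ is stable. It is therefore spanned by a horizontal element:
\[db=\mu(\lambda_1+\lambda_2),\qquad\mu\in\mathbb U^\times,\quad\lambda_l\in\Omega_{E_l/\Lambda_l}\text{ horizontal}.\]
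As $\sigma$ fixes $db$ and exchanges the summands, both $\lambda_l$ are nonzero. In the identity $(\lambda_1+\lambda_2)\wedge(d\lambda_1+d\lambda_2)=0$, the component of bidegree $(2,1)$ is $\lambda_2\wedge d\lambda_1$. Hence $d\lambda_1=0$, and likewise $d\lambda_2=0$.

\medskip
\emph{Reduction to curves.} Put $K'=(KE_2)^{\alg}$, which is independent from $E_1$ over $\Lambda_1$. Choose a variety $Z$ with $\Lambda_1(Z)\subset E_1$ such that $\lambda_1$ is a rational form on $Z$ and $b$ is algebraic over $K'(Z)$. Over $K'$ we have $db=\mu\lambda_1\neq0$. Every $K'$-derivation of $K'(Z)$ annihilating $\lambda_1$ kills $b$, and hence kills the coefficients of its minimal polynomial. One of these is a nonconstant $u\in K'(Z)$, and it satisfies $\lambda_1\wedge du=0$. By the Nullstellensatz we may specialize the coefficients of $u$ and assume $u\in\Lambda_1(Z)\setminus\Lambda_1$. Write $\lambda_1=h\,du$. Since $\lambda_1$ is closed, $h$ is algebraic over $\Lambda_1(u)$.

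So $\lambda_1$ is a form on a curve $C_1$ with $\Lambda_1(C_1)\subset E_1$, and similarly for $\lambda_2$. Now $b$ is algebraic over $K(C_1\times C_2)$, and a coefficient of its minimal polynomial supplies the function $w$ of Lemma \ref{addition}. Let $G,\eta,g_1,g_2$ be given by that lemma. Below we use that a form on a curve which becomes exact in a larger field is already exact: a primitive is algebraic, and one takes its trace.

\medskip
\emph{The group $G$ is not linear.} Otherwise $\lambda_1=dv$ or $\lambda_1=c\,dv/v$ over $K$. Specializing again, we may take $v\in\Lambda_1(C_1)\setminus\Lambda_1$ and $c\in\Lambda_1^\times$. For each of the derivations $\partial$, horizontality gives
\[d(\partial v)=0\qquad\text{or}\qquad\partial c\,\frac{dv}{v}+c\,d\Big(\frac{\partial v}{v}\Big)=0.\]
In the first case all $\partial v$ lie in $\Lambda_1$. In the second, $dv/v$ is not exact, so $\partial c=0$ and all $\partial v/v$ lie in $\Lambda_1$. Either way $v\in\Lambda_1$, a contradiction.

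\medskip
\emph{The group $G$ is not elliptic.} Otherwise write it as $Y^2=X(X-1)(X-t)$ with $t\in K$, and let $(X,Y)$ be the coordinates of $g=g_1+g_2\in G(\mathbb U)$. Then $\lambda_1+\lambda_2=c\,dX/Y$ for some $c\in K^\times$. So $g$ is algebraic over $K(b)$, and $g\notin G(K)$. Horizontality gives
\[\Big(\partial c+\frac{c\,\partial t}{2(X-t)}\Big)\frac{dX}{Y}+d\Big(\frac{c\,\partial X}{Y}\Big)=0.\]
The first term is therefore exact on $G$. If $\partial t\neq0$, it has exactly one pole, of order two, and its primitive would have degree one. So $\partial t=0$. As $dX/Y$ is not exact, it follows that $\partial c=0$ and $\partial X/Y\in K$.

Thus $G$ is defined over $\C$, and the logarithmic derivatives $\partial X/Y$ of $g$ lie in $K$. The logarithmic derivatives are homomorphisms $G(\mathbb U)\to\mathbb U$ with common kernel $G(\C)$. They take the same values on all the conjugates $g^{(1)},\dots,g^{(m)}$ of $g$ over $K(b)$. Hence $mg-\sum_lg^{(l)}\in G(\C)$. But $\sum_lg^{(l)}\in G(K(b))=G(K)$, so $g\in G(K)$. This contradiction completes the induction.
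\end{proof}

\section{Definability and solvability}\label{defin}

\subsection{Preliminaries on the Pfaffian closure}

Definability is always with real parameters. We need the following results about $\Pf$.

\begin{fact}\label{closure}
\leavevmode
\begin{enumerate}
\item \cite{Spe} The structure $\Pf$ is o-minimal. If an analytic germ $u$ satisfies $\partial_iu=G_i(x,u)$ for all $i$, with the $G_i$ analytic and definable, then $u$ is definable near its base point.
\item \cite{LS00} The structure $\Pf$ has analytic cell decomposition.
\item \cite[Main Theorem and Corollary 1]{LS10} Every definable set is a finite union of coordinate projections of sets $Z\cap V_r$ of the following kind. The set $Z$ is semialgebraic. There is a semialgebraic $C^2$ manifold $V_0$ with semialgebraic $C^1$ distributions $TV_0=\mathcal D_0\supset\dots\supset\mathcal D_r$, each of corank one in the preceding one. For $j\geq1$, $V_j$ is a closed submanifold of $V_{j-1}$ whose tangent spaces are given by $\mathcal D_j$.
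\end{enumerate}
\end{fact}

The $V_j$ in (3) are moreover Rolle leaves, which we will not use. The $\mathcal D_j$ are not assumed integrable.

\subsection{The Lie algebra of a function}

For a full field $A$, let $\LL(A)$ be the Lie algebra over $k$ of all $k(x)$-derivations of $A$ that commute with the $\partial_i$.

\begin{defn}\label{defg}
If $f$ has finite order and $F=k(x)\gen f$, we put $\g(f)=\LL(\hat F)$.
\end{defn}

For $k=\C$ this algebra depends neither on the domain nor on any choice.

A $k(x)$-derivation $\xi$ is the same as an $A$-linear form on $W_A$, via $(\theta a)(\xi)=\xi a$. It commutes with the $\partial_i$ exactly when it takes constant values on $H_A$. Since $W_A=A\otimes_kH_A$, we get
\[\LL(A)=\operatorname{Hom}_k(H_A,k).\]
For $\omega\in H_A$, the form $d\omega$ is horizontal and is annihilated by the $\iota_{\partial_i}$. Consequently
\begin{equation}\label{MC}
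d\omega\in\textstyle\bigwedge^2_kH_A,\qquad\omega([\xi,\eta])=-d\omega(\xi,\eta)\quad\text{for }\xi,\eta\in\LL(A).
\end{equation}
A subspace of $\LL(A)$ is \emph{open} if it is the annihilator of a finite-dimensional subspace of $H_A$. A subspace containing an open one is open. A \emph{flag} is a finite chain of open subalgebras $\LL(A)=\h_0\supset\dots\supset\h_s$, each of codimension one in the preceding one. It is \emph{subnormal} if each is an ideal in the preceding one, and it \emph{reaches} $f$ if $\h_s$ kills $f$.

\begin{lem}\label{restrict}
\leavevmode
\begin{enumerate}
\item If $B\subset A$ are full, restriction is a surjective homomorphism $\LL(A)\to\LL(B)$ sending open subspaces to open subspaces.
\item An ideal of $\g(f)$ that kills $f$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\in B$ write $\theta a=\sum b_l\omega_l$ with $b_l\in B$ and $\omega_l\in H_B$. Then $\xi a=\sum b_l\,\omega_l(\xi)\in B$. So restriction is defined, and it is dual to the inclusion $H_B\subset H_A$. This gives (1).

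In the notation of Subsection \ref{horizontal}, we have $\theta a=Y\omega$ with $\omega$ horizontal. So the entries of $Y$ have the form $\eta a_l$ with $\eta\in\g(f)$. In the same way, each $F^{(m+1)}$ is generated over $F^{(m)}$ by elements $\eta c$ with $c\in F^{(m)}$. An ideal that kills $f$ kills $F$. If it kills $F^{(m)}$, then it kills $F^{(m+1)}$, because $\xi\eta c=[\xi,\eta]c+\eta\xi c$. This gives (2).
\end{proof}

\subsection{A criterion for real functions}

\begin{prop}\label{key}
Let $f:U\to\R^m$ be analytic and definable in $\Pf$, with $U\subset\R^n$ a domain. On some subdomain there is a field of functions $F$ of finite type, containing the components of $f$, with the following property. For every full $A\supset F$, the algebra $\LL(A)$ has a flag whose last term kills $F$.
\end{prop}

\begin{proof}
Apply Fact \ref{closure}(3) to the graph of $f$. By definable choice and analytic cell decomposition, one of the sets $Z\cap V_r$ admits an analytic map $\gamma:B\to Z\cap V_r$, defined on a ball $B\subset U$, that lifts $x\mapsto(x,f(x))$. Among all such analytic lifts, on all balls, choose one for which the Zariski closure $X$ of the image has least dimension.

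As $\gamma$ is analytic, $X$ is irreducible and the image of every smaller ball is Zariski dense in $X$. By shrinking $B$, we can thus avoid any given semialgebraic subset of $X$ of smaller dimension. So we may assume that $\gamma(B)$ lies in a connected semialgebraic open subset $X^\circ$ of the regular locus of $X$ such that:
\begin{itemize}
\item $X^\circ\subset Z\cap V_0$;
\item each $\mathcal E_j=\mathcal D_j\cap TX^\circ$ has constant rank;
\item there are pointwise independent Nash $1$-forms $\alpha_1,\dots,\alpha_s$ on $X^\circ$ such that the distinct $\mathcal E_j$ are the kernels of $(\alpha_1,\dots,\alpha_l)$ for $0\le l\le s$.
\end{itemize}

Fix $p\in\gamma(B)$. We construct germs at $p$ of integral manifolds $Y_j\subset V_j$ of $\mathcal E_j$, starting with $Y_0=X^\circ$. If $\mathcal E_j\ne\mathcal E_{j-1}$, then $Y_{j-1}$ is transverse to $V_j$ inside $V_{j-1}$, and we put $Y_j=Y_{j-1}\cap V_j$. If $\mathcal E_j=\mathcal E_{j-1}$, then curves in $Y_{j-1}$ starting at $p$ are tangent to $\mathcal D_j$. They stay in the hypersurface $V_j$ of $V_{j-1}$ by uniqueness for ordinary differential equations, and we put $Y_j=Y_{j-1}$.

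The existence of these integral manifolds shows that
\begin{equation}\label{frob}
d\alpha_l\wedge\alpha_1\wedge\dots\wedge\alpha_l=0\qquad(1\le l\le s)
\end{equation}
at every point of $\gamma(B)$. By Zariski density, \eqref{frob} holds on $X^\circ$. So the $\mathcal E_j$ are analytic foliations and the $Y_j$ are germs of leaves. Since $\gamma$ is tangent to $\mathcal E_r$, its germ lies in $Y_r$. Hence $x:Y_r\to\R^n$ is a submersion.

We claim that $\dim Y_r=n$. Otherwise, take an affine hyperplane $\Pi$ through $p$ transverse to the fibre of this submersion. Then $Y_r\cap\Pi\to\R^n$ is still a submersion. A local analytic section is a lift with values in $Z\cap V_r\cap X\cap\Pi$, contradicting the choice of $\gamma$.

It follows that $\partial_i\gamma$ is the unique vector of $\mathcal E_r$ above the $i$th coordinate vector, so it is a Nash function of $\gamma$. Composition with $\gamma$ embeds the Nash functions on $X^\circ$ in $\mathrm{Mer}(B)$. Let $F$ be generated by $\gamma$, the $\partial_i\gamma$, and the coefficients of the $\alpha_l$. It is a finite extension of $\R(\gamma)$, and is therefore stable under the $\partial_i$. The $\alpha_l$ become independent elements of $\Omega_{F/\R}$ that satisfy \eqref{frob} and annihilate the $\partial_i$. As $s=\dim X-n$, they form a basis of $W_F$.

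By \eqref{frob} we can write $d\alpha_l=\sum_{q\le l}\alpha_q\wedge\beta_{lq}$. Then $\nabla_i\alpha_l=-\sum_{q\le l}\beta_{lq}(\partial_i)\alpha_q$. So over a full field $A\supset F$, the span of $\alpha_1,\dots,\alpha_l$ is stable and has a basis in $H_A$. Its annihilator $\h_l\subset\LL(A)$ is thus open of codimension $l$. It is a subalgebra, since for $\xi,\eta\in\h_l$ and $q\le l$ we have $\alpha_q([\xi,\eta])=-d\alpha_q(\xi,\eta)=0$. Finally, $\h_s$ annihilates $W_F$, so it kills $F$.
\end{proof}

\begin{prop}\label{construct}
Let $f$ have finite order, and suppose that $\g(f)$ has a flag reaching $f$. If $k=\R$, then $f$ is somewhere definable in $\Pf$. If $k=\C$ and the flag is subnormal, then some germ of $f$ is obtained by quadratures.
\end{prop}

\begin{proof}
Choose $\omega_1,\dots,\omega_s\in H=H_{\hat F}$ such that $\h_l$ is the annihilator of $\omega_1,\dots,\omega_l$. By \eqref{MC},
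\[d\omega_l\in\sum_{q\le l}\omega_q\wedge H,\qquad\text{and}\quad d\omega_l\in\sum_{q<l}\omega_q\wedge H\ \text{ in the subnormal case}.\]
Since $\h_s$ kills $f$, the form $\theta f$ is an $\hat F$-linear combination of the $\omega_l$.

These finitely many identities hold over a finitely generated $k$-subalgebra of $\hat F$ containing $x$, $f$ and the $\partial_if$. After localizing, this is the coordinate ring of a smooth affine variety $X$ on which the $\omega_l$ are pointwise independent. Write $\phi$ for the regular function on $X$ corresponding to $f$. On a small ball, the generators of the algebra define an analytic map $\gamma$ into $X(k)$, with $x\circ\gamma=\mathrm{id}$, $\phi\circ\gamma=f$ and $\gamma^*\omega_l=0$. Fix a point $p$ of its image. Let $Y_l$ be the germ at $p$ of the leaf of $\omega_1=\dots=\omega_l=0$. It contains the germ of $\gamma$.

Call an analytic germ \emph{admissible} if it is definable in $\Pf$ (for $k=\R$), or obtained by quadratures (for $k=\C$). We show that each $Y_l$ has an admissible parametrization. For $Y_0=X(k)$ this is the implicit function theorem. In an admissible parametrization of $Y_{l-1}$, the form $\omega_l$ is nonvanishing and integrable, with admissible coefficients. For $k=\R$, its leaf $Y_l$ is the graph of a function to which Fact \ref{closure}(1) applies. In the subnormal case, $\omega_l$ is closed on $Y_{l-1}$, and $Y_l$ is a regular level set of a primitive. This completes the induction.

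On $Y_s$ the form $\theta f$ vanishes, so $\phi$ is locally constant on the fibres of the submersion $x:Y_s\to k^n$. Hence $f=\phi\circ\gamma_1$ for every local section $\gamma_1$ through $p$. The implicit function theorem gives an admissible section.
\end{proof}

\begin{thm}\label{realcrit}
A real analytic function $f$ on a domain in $\R^n$ is somewhere definable in $\Pf$ if and only if it has finite order and, for some choice of $\hat F$, the algebra $\g(f)$ has a flag reaching $f$.
\end{thm}

\begin{proof}
Sufficiency is Proposition \ref{construct}. For necessity, push the flag of Proposition \ref{key} to $\g(f)$ by Lemma \ref{restrict}(1), and omit repetitions.
\end{proof}

For linear equations, definability gives nothing new.

\begin{cor}
A real solution $f$ of a linear ordinary differential equation over $\R(x)$ is somewhere definable in $\Pf$ if and only if it is somewhere $\R$-Pfaffian.
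\end{cor}

\begin{proof}
Suppose $f$ is definable on an interval without singular points. Let $K$ be the algebraic closure of $\R(x)$ in the Picard--Vessiot extension on that interval. Let $N$ be the smallest Picard--Vessiot subextension over $K$ containing $f$, and $G$ its group, which is connected. By Fact \ref{kolchin}(2), $N$ is full and $\LL(N)=\Lie G$. Apply Proposition \ref{key} with a full field containing $N$, and push the flag to $\LL(N)$. Lemma \ref{lie}, applied to the stabilizer of $f$, shows that $G$ is $\R$-eulerian. Now use Lemma \ref{euler}. The converse is Fact \ref{closure}(1).
\end{proof}

\subsection{Holomorphic functions}

We write $\g^{(m)}$ for the derived series of a Lie algebra $\g$. The first lemma explains why $\mathfrak{sl}_2$ is allowed for real functions but not for holomorphic ones.

\begin{lem}\label{hyperplane}
Let $\g$ be a complex Lie algebra, of any dimension. A real subalgebra $\h$ of real codimension one contains $[\g,\g]$.
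\end{lem}

\begin{proof}
The subspace $\mathfrak m=\h\cap\ii\h$ is a complex hyperplane. For $\xi\in\mathfrak m$ and $\eta\in\h$, both $[\xi,\eta]$ and $\ii[\xi,\eta]=[\ii\xi,\eta]$ lie in $\h$. So $[\mathfrak m,\h]\subset\mathfrak m$. Since $\g=\mathfrak m+\C\eta$ for some $\eta\in\h$, we get $[\g,\g]\subset\mathfrak m$.
\end{proof}

\begin{lem}\label{subnormal}
If $\g=\LL(A)$ is solvable, then every open subalgebra $\mathfrak p$ contains the last term of a subnormal flag.
\end{lem}

\begin{proof}
We prove by induction on $m$ that if $\mathfrak p\supset\g^{(m)}$, then some subnormal flag has its last term between $\g^{(m)}$ and $\mathfrak p$. This is trivial for $m=0$, and for large $m$ it is the lemma.

Suppose $\mathfrak p\supset\g^{(m+1)}$. The induction hypothesis for $\mathfrak p+\g^{(m)}$ gives a subnormal flag ending at some $\mathfrak q$ with $\g^{(m)}\subset\mathfrak q\subset\mathfrak p+\g^{(m)}$. Put $\mathfrak p'=\mathfrak p\cap\mathfrak q$, so that $\mathfrak q=\mathfrak p'+\g^{(m)}$. Let $\mathfrak n$ be the kernel of the action of $\mathfrak p'$ on the finite-dimensional space $\mathfrak q/\mathfrak p'$. It is an ideal of $\mathfrak p'$, and it is open by \eqref{MC}. It contains $\mathfrak p'\cap\g^{(m)}$, because
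\[[\mathfrak p'\cap\g^{(m)},\mathfrak q]\subset\mathfrak p'+\g^{(m+1)}=\mathfrak p'.\]
Hence $\g^{(m+1)}\subset\mathfrak n$, and $[\mathfrak n,\g^{(m)}]\subset\mathfrak p'\cap\g^{(m)}\subset\mathfrak n$. So $\mathfrak n$ is an ideal of $\mathfrak q$. The quotient $\mathfrak q/\mathfrak n$ is finite-dimensional and solvable, and the flag extends to a subnormal flag ending at $\mathfrak n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Assume (1). Apply Proposition \ref{key} to $(\re f,\im f)$, with $A=\hat F$. Since $f\in\tilde F$, it has finite order. By Lemma \ref{hol}, the field $E=A^{\hol}$ is full, and it contains $f$.

Extend the elements of $\LL(A)$ to $\tilde A$ by $\C$-linearity. As $H_E\subset H_A\otimes\C$, they preserve $E$, exactly as in Lemma \ref{restrict}(1). This gives a homomorphism of real Lie algebras $\LL(A)\to\LL(E)$, which we claim is onto. By the disjointness in Lemma \ref{hol}, $H_E\cap\overline{H_E}=0$. So any complex linear form on $H_E$ extends to a form on $H_E\oplus\overline{H_E}$ commuting with conjugation. The latter is the complexification of a real linear form on a subspace of $H_A$, and this extends to $H_A$. The claim follows.

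Composing with the surjection $\LL(E)\to\g(f)$, we push the flag to a chain of real subalgebras $\g(f)=\h_0\supset\dots\supset\h_s$. Each has real codimension at most one in the preceding one, and $\h_s$ kills $f$. Suppose $\g(f)^{(l)}\subset\h_l$. Then $\g(f)^{(l)}\cap\h_{l+1}$ has real codimension at most one in the complex algebra $\g(f)^{(l)}$. By Lemma \ref{hyperplane}, $\g(f)^{(l+1)}\subset\h_{l+1}$. So the ideal $\g(f)^{(s)}$ kills $f$, and it is zero by Lemma \ref{restrict}(2). This proves (2).

Assume (2). The elements of $\g(f)$ that kill $f$ form an open subalgebra, as one sees by expanding $\theta f$ in horizontal forms. Lemma \ref{subnormal} and Proposition \ref{construct} give a germ of $f$ obtained by quadratures. Since (2) is inherited by every subdomain, (3) follows.

Finally, the operations that generate the class in (3) preserve local definability in $\Pf$. For primitives, apply Fact \ref{closure}(1) to the real and imaginary parts. So (3) implies (1).
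\end{proof}

\subsection{Consequences}

When $\g(f)$ has finite dimension, the restricted Pfaffian functions already suffice.

\begin{prop}\label{restricted}
If $f$ is holomorphic of finite order and $\g(f)$ is solvable of finite dimension, then $f$ is somewhere definable in $\R_{\mathrm{rPfaff}}$.
\end{prop}

\begin{proof}
Use the proof of Proposition \ref{construct} with a flag ending at $0$. The $\omega_l$ then form a basis of $H_{\hat F}$; let $\xi_l$ be the dual basis. By the theorems of Ado and Lie, we may regard $\g(f)$ as an algebra of upper triangular matrices. By \eqref{MC}, the matrix $\omega=\sum\omega_l\xi_l$ satisfies $d\omega+\omega\wedge\omega=0$. Let $\Phi$ be the solution near $p$ of $d\Phi=\Phi\omega$, $\Phi(p)=I$. Then $Y_s$ is the germ of $\{\Phi=I\}$.

The system is triangular. So, in algebraic local coordinates on $X$, the entries of $\Phi$ arise from algebraic functions by ring operations, primitives and exponentials. The image of $\gamma$ is Zariski dense in $X(\C)$ viewed as a real variety, by the disjointness argument of Lemma \ref{hol}. We may therefore choose $p$ so that these algebraic functions have Pfaffian real and imaginary parts near $p$. By the first paragraph of the proof of Theorem \ref{B}, the same holds for $\Phi$. Locally, the graph of $f$ is the image of $Y_s$ under $(x,\phi)$.
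\end{proof}

\begin{cor}\label{internal}
Let $f$ be a holomorphic function of one variable whose type over $\C(z)^{\alg}$ is internal to the constants, with binding group $G$. Then $\g(f)\cong\Lie G$, and:
\begin{enumerate}
\item $f$ is somewhere definable in $\Pf$, or equivalently in $\R_{\mathrm{rPfaff}}$, if and only if $G$ is solvable;
\item $\re f$ is somewhere Pfaffian if and only if $G$ is solvable and linear.
\end{enumerate}
\end{cor}

\begin{proof}
Let $N$ be the strongly normal extension of Fact \ref{kolchin}(1). By Fact \ref{kolchin}(2), it is full and $\LL(N)=\Lie G$. The kernel of the surjection $\LL(N)\to\g(f)$ is an ideal that kills $f$. As $G$ is connected, this ideal is $G$-stable. It therefore kills all conjugates of $f$, and is zero. Now (1) follows from Theorem \ref{C} and Proposition \ref{restricted}.

If $\re f$ is somewhere Pfaffian, then $f$ is Liouvillian, hence $\C$-Pfaffian and definable somewhere. So $G$ is linear by Fact \ref{fjn} and solvable by (1). Conversely, if $G$ is solvable and linear, then $N$ is Liouvillian by the Lie--Kolchin theorem, and Theorem \ref{B} applies.
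\end{proof}

\begin{proof}[Proof of the Corollary of the introduction]
Over $\C(z)^{\alg}$, the Airy equation and the equation of ${}_2F_1(\frac12,\frac12;1;z)$ have Galois group $\mathrm{SL}_2$. This group acts faithfully and transitively on the nonzero solutions, so it is the binding group of each of them. Apply Corollary \ref{internal}.

By Mahler's theorem \cite{Mah}, $F=\C(z,j,j',j'')$ has transcendence degree three over $\C(z)$. The Schwarzian equation of $j$ expresses $j'''$ as an element of $F$, and is satisfied by $j\circ g$ for every M\"obius transformation $g$. Differentiating in $g$ shows that $Pj'$ solves the linearized equation whenever $P\in\C[z]$ has degree at most two. So the $\C(z)$-derivation $\xi_P$ of $F$ given by
\[\xi_P(j^{(m)})=(Pj')^{(m)},\qquad m=0,1,2,\]
commutes with $d/dz$. The $\xi_P$ form a three-dimensional space of horizontal elements in the dual of $W_F$. Hence $F$ is full and $\hat F=F$. Since $[\xi_P,\xi_Q]=\xi_{QP'-PQ'}$, we get $\g(j)\cong\mathfrak{sl}_2(\C)$. This algebra is not solvable, and Theorem \ref{C} applies.
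\end{proof}

Our nondefinability results pass to every reduct of $\Pf$. In the other direction, we have obtained definability in $\R_{\mathrm{rPfaff}}$ only when $\g(f)$ has finite dimension.

\begin{ques}
Is every germ obtained by quadratures somewhere definable in $\R_{\mathrm{rPfaff}}$? A test case is $\int\wp_1(z)\wp_2(z)\,dz$ for two nonisogenous lattices.
\end{ques}

\end{document}
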